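# Coloring 24-Colorable Graphs with $2^{(\log n)^{\Omega(1/\log\log\log n)}}$ Colors Is Quasi-NP-Hard

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Approximate-Coloring$(k,Q)$ when $k$ is an absolute constant and $Q$ grows with the number $n$ of vertices. We prove that the problem is hard, under randomized quasi-polynomial reductions, for $k=24$ and $Q=2^{(\log n)^{c/\log\log\log n}}$. In the soundness case the graph has no independent set of relative size $1/Q$. No games conjecture is assumed.

The proof uses a new short code of polynomial dimension, an entropy argument for rank-one consistency tests, and a sparsification step that turns almost proper colorings into proper ones.

## 1 Introduction

Write $\chi(G)$ for the chromatic number of a graph $G$. Our subject is the following problem.

**Approximate-Coloring$(k,Q)$:** Given a graph $G$ on $n$ vertices, distinguish $\chi(G)\le k$ from $\chi(G)\ge Q$.

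All known polynomial-time algorithms need $Q=n^{\Omega(1)}$. The bound is $O(n^{0.1537})$ for $k=3$ [DKYY26], and semidefinite programming gives $\tilde O(n^{1-3/(k+1)})$ in general [KMS98].

Dinur, Mossel and Regev [DMR09] derived hardness for all constants $3\le k<Q$ from variants of Khot's conjectures. They asked how fast $Q$ can be made to grow with $n$. Dinur and Shinkar [DS10] reached polylogarithmic $Q$, assuming a quantitative form of the 2-to-1 conjecture.

Unconditional results were for a long time limited to $Q$ bounded in terms of $k$ [BBKO21, WZ20]. Fei, Minzer and Wang [FMW26] recently settled the case of constant $Q$ by proving the 4-to-1 conjecture. They note that their proof allows $Q$ to grow like an iterated logarithm. A different proof, which also excludes independent sets of any constant density, appears in [OAI26]. For hypergraphs much larger gaps have long been known: $2^{(\log n)^{\Omega(1)}}$ colors are hard for 2-colorable 12-uniform hypergraphs [KS14]. We come close to that bound for graphs.

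**Theorem 1.1.** *There are a constant $c>0$ and a randomized quasi-polynomial time reduction from 3SAT to graphs with the following property. Let $n$ be the number of vertices of the output $G$, and let*
$$Q=2^{(\log n)^{c/\log\log\log n}}.$$
*With probability at least $0.9$:*

- *if the formula is satisfiable, then $\chi(G)\le 24$;*
- *otherwise, $G$ has no independent set of size $n/Q$.*

Hence Approximate-Coloring$(24,Q)$ has no quasi-polynomial algorithm unless $\mathrm{NP}\subseteq\mathrm{BPTIME}(2^{\mathrm{polylog}})$. This $Q$ exceeds $\exp(2^{(\log\log n)^{1-\epsilon}})$ for every $\epsilon>0$.

**Constructions:** We start from linear equations over $\mathbb F_2$. A vertex is a pair $(M,\alpha)$. Here $M$ is an affine map from the solutions of polylogarithmically many equations to a label space $Y$, and $\alpha$ describes a function from labels to the circle. Such rank-one tests on $M$ come from the proof of the 2-to-2 theorem [DKKMS18, KMS23, BKS19]. Circle-valued functions compared in the supremum distance come from [OAI26].

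An edge changes $M$ by two rank-one terms and moves $\alpha$ close to its antipode. Two bits of the label are made part of the color, in the spirit of [BK22]. They detect whether the label has changed.

**Techniques:** Four things are needed to keep the graph small.

- The long code on $Y$ is too large, and Reed–Muller short codes [BGH+15, DHSV15] need growing degree. We use sums of tables indexed by Reed–Solomon symbols (Section 3). Their expansion is proved with Hankel systems, as in recent hardness proofs for lattice problems; see [HS26] and its references.
- The covering property used in the 2-to-2 theorem needs exponentially many equations in $\dim Y$. We instead bring a variable into $M$ gradually, along paths that survive the removal of all but a small fraction of the directions (Lemma 4.1). The paths use the degree reduction of [ALMSS98, DFKRS11] and the advice point of [STV01].
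- We find linear structure through an easy case of the entropic Freiman theorem [Tao10], in place of the Grassmann expansion theorem.
- Linear equations have imperfect completeness. We arrange that the monochromatic edges have tiny spectral norm, so that after random sparsification they form a forest. Random sparsification was used for almost coloring in [HMS23].

**Future work:** Our result falls short in two ways. We do not reach $k=3$, since the arc-graph reduction of [WZ20] takes logarithms of $Q$. We also do not reach $Q=2^{(\log n)^{\Omega(1)}}$. The factor $\log\log\log n$ comes only from the size bound in Lemma 4.1, and a polynomial bound there would remove it.

## 2 Preliminaries

Logarithms are to base 2. The letter $C$ denotes sufficiently large absolute constants. Parameters such as $t$ are assumed large.

### 2.1 Probabilistic tools

The following forms of Markov's inequality are immediate.

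**Fact 2.1.** *Let $f,g\ge0$ be functions on a finite probability space, and let $\mathcal F$ be a partition of the space. Draw a point with density proportional to $f$. For any set $G$, each of these events has probability at most $\theta$:*

1. $\mathbf E(g|\mathcal F)/\mathbf E(f|\mathcal F)>\theta^{-1}\,\mathbf Eg/\mathbf Ef$;
2. $\mathbf E(f|\mathcal F)<\theta\,\mathbf Ef$;
3. *the point is in $G$ and $\mathbf E(f1_G|\mathcal F)<\theta\,\mathbf E(f|\mathcal F)$.*

**Lemma 2.2.** *Let $(W,X_1,\dots,X_r,A)$ be random variables. Suppose the law of $(W,X)$ has density at most $2^D$ with respect to a law under which the $X_i$ are independent given $W$. Suppose that for each $i$, the value $A$ lies in a set of size at most $2^D$ determined by $(W,X_{-i})$. Then $H(A|W)\le(2r+1)D$.*

*Proof.* We have $H(A|W,X)\le D$. Also
$$I(A;X|W)\le\sum_i\big(H(X_i|W)-H(X_i|A,W,X_{-i})\big)=\sum_i\big(I(X_i;X_{-i}|W)+I(X_i;A|W,X_{-i})\big).$$
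The density bound gives $I(X_i;X_{-i}|W)\le D$, and the bound on the sets gives $I(X_i;A|W,X_{-i})\le D$. ∎

We use two published theorems.

- **Parallel repetition [Rao11].** If a projection game has value at most $1-\epsilon$, its $r$-fold repetition has value at most $2^{-\Omega(\epsilon^2r)}$.
- **Hypercontractivity [Wei80].** If a trigonometric polynomial $f$ on a torus has integer frequencies of $\ell_1$-norm at most $D$, then $\|f\|_4\le3^{D/2}\|f\|_2$. This is the tensor power of the inequality for the Poisson kernel on the circle.

### 2.2 Linear equations

**Theorem 2.3 ([KP06]).** *There are constants $c_1,c_2>0$ and a quasi-polynomial time reduction from 3SAT to systems of equations over $\mathbb F_2$ with at most three variables each. Let $N$ be the size of the output. In the satisfiable case, some assignment violates at most a $2^{-(\log N)^{c_1}}$ fraction of the equations. Otherwise, every assignment violates at least a $(\log N)^{-c_2}$ fraction.*

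We need the errors to be spread evenly. A *labeling* assigns a bit to each variable and a solution to each equation. An incidence $(e,p)$ of an equation and one of its variables is *broken* if the two labels disagree on $x_p$.

**Lemma 2.4.** *The system in Theorem 2.3 can be transformed, in time $2^{\mathrm{polylog}N}$, into one with three distinct variables per equation, such that:*

- *in the satisfiable case, some labeling breaks at most a $\beta=2^{-(\log N)^{c_1}}$ fraction of the incidences at every variable;*
- *otherwise, every labeling breaks at least an $\epsilon_0=(\log N)^{-O(1)}$ fraction of all incidences.*

The proof is in Appendix A.

### 2.3 Sparsification

A *weighted graph* is a reversible Markov operator $A$ on a finite set, with stationary measure $\mu$. We assume that the values of $\mu$ are positive multiples of $1/n_0$. The *monochromatic part* of $A$ under a coloring is obtained by setting all other entries to zero.

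**Lemma 2.5.** *Let $0<\delta,\gamma<1$ and $\Delta=32/(\gamma\delta^2)$. In randomized time $\Delta^{O(\log n_0)}$ one can produce a graph $G$ on $n\ge n_0$ vertices such that, with probability at least $0.9$:*

1. *if some $k$-coloring of $A$ has a monochromatic part of norm at most $1/(2\Delta)$, then $\chi(G)\le2k$;*
2. *if $\langle1_I,A1_I\rangle\ge\gamma$ whenever $\mu(I)\ge\delta$, then $G$ has no independent set of size $2\delta n$.*

*Proof.* Put $g=\lceil\log n_0\rceil+7$ and $n=n_0\lceil100g^2\Delta^g\rceil$. Make $\mu(v)n$ copies of each vertex $v$. Join distinct copies of $v$ and $v'$ independently with probability $\Delta A(v,v')/(\mu(v')n)$. Then delete every edge that lies on a cycle of length at most $g$.

The expected number of $j$-cycles is at most $\mathrm{tr}(\Delta A)^j\le n_0\Delta^j$. So, with probability $0.99$, at most $n$ edges are deleted.

For (1), the expected number of monochromatic $j$-cycles is at most $n_02^{-j}$. With probability $0.99$ there is none of length greater than $g$. The monochromatic edges of $G$ then form a forest, and one more bit of color makes the coloring proper.

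For (2), fix a set of $2\delta n$ copies. The vertices having at least a $\delta$ fraction of their copies in the set have measure at least $\delta$. So the set spans at least $\Delta n\delta^2\gamma/2-\Delta n_0\ge15n$ edges in expectation before deletion. By the Chernoff bound it spans more than $2n$ edges, except with probability $e^{-5n}$. Take a union bound over all sets. ∎

## 3 A Short Code on the Torus

Let $F$ be a field of characteristic 2 with $q$ elements. Let $Y_0$ be an $\mathbb F_2$-space of polynomials over $F$ of degree less than $d$. Its elements are called *labels*.

Let $\mathbb T=\mathbb R/\mathbb Z$. A *table* is a point $\varphi\in\mathbb T^{F\times F}$, and its *block* $x$ is $\varphi(x,\cdot)$. A table defines the function
$$\Phi(y)=\sum_{x\in F}\varphi(x,y(x)),\qquad y\in Y_0.$$
Let $\mathrm{dist}(\varphi,\varphi')$ be the maximum over $y$ of the circle distance between $\Phi(y)$ and $\Phi'(y)$. Let $\varphi^\dagger$ be $\varphi$ with $1/2$ added to block $0$, so that $\Phi^\dagger=\Phi+1/2$.

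The group $Y_0$ acts on tables by translating the argument of $\Phi$. We write $\mu$ for uniform measure, and $1_y$ for the indicator vector of $\{(x,y(x)):x\in F\}$.

Given an integer $t$, the *gadget* $\mathcal G$ has as vertices the tables whose entries are multiples of $1/(100tq)$. Two vertices $\alpha,\alpha'$ are adjacent if $\mathrm{dist}(\alpha^\dagger,\alpha')<1/6$. This is a Cayley graph. Every label $y$ gives a proper 3-coloring of it, according to the third of the circle that contains $\Phi(y)$.

The main result of this section decodes sets that are nearly independent. Its list size does not depend on $d$ or $q$.

**Theorem 3.1.** *There are $\eta=t^{-O(1)}$ and $T_0=t^{O(1)}$ such that the following holds whenever $q\ge(dt)^C$. Let $(M,K)$ be finite random variables, and let sets $I_M\subseteq\mathcal G$ satisfy $\mathbf E\mu(I_M)\ge2^{-t}$. Draw $M,M'$ independently given $K$, and draw a uniform edge $(\alpha,\alpha')$. Suppose that*
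$$\Pr[\alpha\in I_M,\ \alpha'\in I_{M'}]\le\gamma:=(|\mathcal G|e^{100t})^{-4}.$$
*Then there are lists $\mathcal L(K)\subseteq Y_0$ of size at most $2^{T_0}$ such that, with probability at least $2^{-T_0}$ over $M$, some label $y$ satisfies*
$$\Pr[y\in\mathcal L(K)\mid M]\ge\eta.$$
*The list depends only on the law of $I_M$ given $K$, and is equivariant under translations.*

We first show that small sets of tables expand. Write $E^\epsilon$ for the closed $\epsilon$-neighborhood of $E$ with respect to $\mathrm{dist}$.

**Lemma 3.2.** *Let $0<\epsilon<1/2$ and $q\ge(d/\epsilon)^C$. If $E$ is a closed set of tables with $\mu(E)\le2^{-C/\epsilon^2}$, then $\mu(E^\epsilon)\ge2\mu(E)$.*

*Proof.* Suppose that $\mu(E^\epsilon)<2\mu(E)$. Put $L=2/\epsilon$ and $f=(1-L\,\mathrm{dist}(\cdot,E))_+$. The function $f$ depends only on $\Phi$. Hence each of its frequencies is an integer combination $z=\sum_yn_y1_y$. Write $z_x$ for block $x$ of $z$.

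Put $D=\lceil16L^2\rceil$ and $R=\lfloor q/(30Dd)\rfloor$. Call a frequency $z$ *short* if $\|z_x\|_1\le R$ for all $x$, and $\|z_x\|_1\le D$ for at least half of all $x$.

*Most of the Fourier weight is on short frequencies.* In each block, $f$ is $L$-Lipschitz for the supremum norm. So $\|\nabla_xf\|_1\le L$ almost everywhere, and
$$\sum_z|\hat f(z)|^2\|z_x\|_2^2\le L^2\mu(E).\tag{1}$$
Since $\|z_x\|_1\le\|z_x\|_2^2$, the frequencies that fail the second condition have weight at most $\mu(E)/8$.

Now fix $x$ and consider frequencies with $\|z_x\|_1>R$. If $z_x$ has fewer than $R^{4/5}$ nonzero entries, then $\|z_x\|_2^2\ge R^{6/5}$. By (1), these frequencies have weight at most $L^2R^{-6/5}\mu(E)$.

For the others, put $s=R^{-1/2}$. Let $f_1$ be the average of $f$ over a uniform shift of block $x$ in $[-s,s]^F$, and let $f_2=f-f_1$. Since $s\|z_x\|_2\ge1$, averaging multiplies $\hat f(z)$ by a product of sinc factors of modulus at most $1/2$. Thus $|\hat f_2(z)|\ge|\hat f(z)|/2$.

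The function $f_2$ is supported on $E^\epsilon$, is bounded by $Ls$, and has $\|\nabla_xf_2\|_1\le2L$. Its variance along one coordinate is at most $2Ls$ times its total variation along that coordinate. Therefore
$$\sum_z|\hat f_2(z)|^2\,|\mathrm{supp}\,z_x|=\sum_{w\in F}\mathbf E\,\mathrm{Var}_{(x,w)}f_2\le8L^2s\,\mu(E).$$
So these frequencies have weight $O(L^2R^{-13/10}\mu(E))$.

Summing over the $q$ blocks gives weight $O(qL^2R^{-6/5}\mu(E))$, which is at most $\mu(E)/8$ by the assumption on $q$. Let $\Pi$ be the projection onto short frequencies. Since $\|f\|_2^2\ge\mu(E)$, we get $\|\Pi f\|_2^2\ge\mu(E)/2$.

*Short frequencies are hypercontractive.* Put $R'=2R+4D+1$. To $z=\sum n_y1_y$ associate
$$S_z=\prod_y(1-y(X)V)^{n_y}\in F[X][[V]]\pmod{V^{R'}}.$$
The coefficient of $V^j$ has degree at most $jd<q$ in $X$. At $X=x$ the series equals $\prod_w(1-wV)^{z_x(w)}$. So $S_z$ depends only on $z$, and $S_{z+z'}\equiv S_zS_{z'}$.

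Let $z$ be short. Consider the linear system on the coefficients of a polynomial $B$ of degree at most $D$ in $V$ which says that $BS_z$ has no terms of degree $D+1,\dots,R'-1$. This system has a nonzero solution at each $x$ with $\|z_x\|_1\le D$. Its maximal minors therefore vanish at $q/2$ points. They have degree at most $(D+1)R'd<q/2$, so they vanish identically. We obtain nonzero $A_z,B_z\in F(X)[V]$ of degree at most $D$ with $B_zS_z\equiv A_z$.

The rational function $A_z/B_z$ equals $1$ at $V=0$. It is therefore determined by the exponents of its irreducible factors. Let $\iota(z)$ be the vector of these exponents, with the extra entry $\sum_yn_y=\sum_wz_x(w)$. Then $\|\iota(z)\|_1\le3D$. The map $\iota$ has two further properties on short frequencies.

- If $z_1+z_2=z_3+z_4$, then $A_1A_2B_3B_4\equiv A_3A_4B_1B_2$. Both sides have degree at most $4D<R'$, so they are equal. Hence $\iota(z_1)+\iota(z_2)=\iota(z_3)+\iota(z_4)$.
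- If $\iota(z)=\iota(z')$, then $S_z\equiv S_{z'}$ modulo $V^{R'-2D}$. For each $x$, the rational function $\prod_w(1-wV)^{z_x(w)-z'_x(w)}$ has degree at most $2R$ and is $1$ modulo $V^{2R+1}$. It therefore equals $1$. Together with the extra entry, this gives $z=z'$.

Expanding fourth powers, we see that $\|\Pi f\|_4$ is at most the 4-norm of the polynomial with coefficient $|\hat f(z)|$ at frequency $\iota(z)$. Hypercontractivity gives $\|\Pi f\|_4\le3^{3D/2}\|\Pi f\|_2$. Hence
$$\|\Pi f\|_2^2=\langle f,\Pi f\rangle\le\|f\|_{4/3}\|\Pi f\|_4\le(2\mu(E))^{3/4}\,3^{3D/2}\|\Pi f\|_2.$$
This forces $\mu(E)\ge2^{-O(D)}$, a contradiction. ∎

*Proof of Theorem 3.1.* Put $\lambda=100t$, and define
$$h_M=\exp(-\lambda\,\mathrm{dist}(\cdot,I_M)),\qquad h_K=\mathbf E[h_M\mid K].$$
The distance to the empty set is taken to be $1/2$. Rounding a table to a vertex of $\mathcal G$ moves it by at most $1/(2\lambda)$. So $\kappa:=\mathbf E\int h_M\ge2^{-t-1}$.

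Almost everywhere, the distance is locally given by a single label. Hence
$$\nabla h_M=\sum_ym_M(y)1_y,\qquad\sum_y|m_M(y)|\le\lambda h_M.$$
The same holds for $h_K$, with $m_K=\mathbf E[m_M|K]$.

Let $P$ add independent Gaussian noise of variance $s^2/q$ to each entry, where $s=1/(100\lambda)$. We write $\bar h=Ph$ and $\bar m=Pm$. Call $y$ *heavy* for $K$ at $\varphi$ if $|\bar m_K(y)|\ge\bar h_K/(4\lambda)$ there.

*The lists.* Put $\tau=10^{-5}\lambda^{-3}$ and $\epsilon=\tau/(16\lambda^2)$. Let $o_y(\varphi)$ be the oscillation of $\ln h_K$ on the segment $\{\varphi+r1_y/q:|r|\le1\}$. Let $E_y=\{o_y\ge\tau\}$, and set
$$\mathcal L(K)=\{y:\mu(E_y)\ge2^{-C/\epsilon^2-4\lambda}\}.$$

Distinct labels agree on fewer than $d$ points. So the derivative of $\ln h_K$ along the segment is $m_K(y)/h_K$, up to an error $\lambda d/q\le\tau/8$. If $o_y\ge\tau/2$, then $|m_K(y)|/h_K$ has integral at least $\tau/4$ on the segment. It follows that $\sum_y\mu\{o_y\ge\tau/2\}\le8\lambda/\tau$.

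In particular, $|\mathcal L(K)|\le2^{t^{O(1)}}$. The function $o_y$ is $2\lambda$-Lipschitz, so $E_y^{4\lambda\epsilon}\subseteq\{o_y\ge\tau/2\}$. Applying Lemma 3.2 $4\lambda$ times gives
$$\sum_{y\notin\mathcal L(K)}\mu(E_y)\le2^{-4\lambda}\cdot8\lambda/\tau.\tag{2}$$

Suppose $y$ is heavy at $\varphi$. Then the derivative of $\bar h_K$ in direction $1_y/q$ has modulus at least $\bar h_K/(8\lambda)$. Let $\omega$ be the noise, and let $s\zeta1_y/q$ be its component along $1_y$, so that $\zeta$ is standard normal. The derivative equals
$$\frac1{2s}\,\mathbf E\Big[\zeta\,\big(h_K(\varphi+\omega)-h_K(\varphi+\omega-2s\zeta1_y/q)\big)\Big].$$
If $|\zeta|\le1/(2s)$ and $\varphi+\omega\notin E_y$, the difference has modulus at most $2\tau h_K(\varphi+\omega)$. So the derivative has modulus at most
$$2500\lambda^2\big(2\tau\bar h_K+P1_{E_y}\big)+e^{-\lambda^2}.$$
Since $\bar h_K\ge e^{-\lambda/2}$, we conclude that $P1_{E_y}(\varphi)\ge e^{-\lambda}$. Combining this with (2),
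$$\mu\{\varphi:\text{some }y\notin\mathcal L(K)\text{ is heavy at }\varphi\}\le e^{-\lambda}.\tag{3}$$

*Heavy labels exist.* Let $I_K=\{\alpha:\Pr[\alpha\in I_M|K]\ge\gamma^{1/4}\}$. Except with probability $|\mathcal G|^2\gamma^{1/2}+|\mathcal G|\gamma^{1/4}\le2e^{-\lambda}$, the set $I_K$ is independent and contains $I_M$. If $I_K$ is independent, then one of $\varphi,\varphi^\dagger$ is at distance at least $1/12$ from it. Writing $h^\dagger(\varphi)=h(\varphi^\dagger)$, we get
$$\mathbf E\int\min(h_K,h_K^\dagger)\le e^{-\lambda/12}+2e^{-\lambda}\le\kappa/100.$$

The gradient bound gives $\|\bar h_K-h_K\|_1\le s\lambda\|h_K\|_1$. So $\mathbf E\int\min(\bar h_K,\bar h_K^\dagger)\le3\kappa/100$. By Cauchy–Schwarz,
$$\mathbf E\big\|\bar h_K^{1/2}-(\bar h_K^\dagger)^{1/2}\big\|_2^2\ge\kappa.$$

Adding $1/2$ to any one block has the same effect on $\Phi$ as $\dagger$. The Poincaré inequality in block $x$ therefore gives $\mathbf E\int\|\nabla_x\bar h_K\|_2^2/\bar h_K\ge\kappa$ for every $x$. On the other hand,
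$$\mathbf E_x\|\nabla_x\bar h_K\|_2^2\le\|\bar m_K\|_2^2+(d/q)\lambda^2\bar h_K^2.$$

Now draw $(M,K,\varphi)$ with density $\bar h_M(\varphi)/\kappa$. The last two inequalities show that $\|\bar m_K/\bar h_K\|_2^2$ has mean at least $1/2$. This quantity is at most $\lambda\max_y|\bar m_K(y)|/\bar h_K$, which is at most $\lambda^2$. So, with probability at least $1/(4\lambda^2)$, some label $y$ is heavy for $K$. By (3), with probability at least $1/(8\lambda^2)$ such a label exists and lies in $\mathcal L(K)$.

*A common label.* Given $(K,\varphi)$, the mean of $\bar m_M(y)/\bar h_M$ is $\bar m_K(y)/\bar h_K$. So, with conditional probability at least $1/(8\lambda^2)$, the heavy label satisfies $|\bar m_M(y)|\ge\bar h_M/(8\lambda)$. At most $8\lambda^2$ labels satisfy this for a given $(M,\varphi)$.

Given $(M,\varphi)$, the variable $K$ has its original conditional law. Hence, with probability at least $1/(128\lambda^4)$ over $(M,\varphi)$, one of these labels lies in $\mathcal L(K)$ with conditional probability at least $\eta=1/(1024\lambda^6)$. The density we used is at most $1/\kappa$, so the theorem follows. ∎

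## 4 Approximate Coloring

Section 4.1 describes the directions in which edges move. Section 4.2 gives the reduction, and Sections 4.3 and 4.4 prove its completeness and soundness. Section 4.5 sets the parameters.

### 4.1 Directions

Let $Y$ be the dual of the space of polynomials over $F$ of degree less than $d$. Let $\ell=d\log q$ be its dimension over $\mathbb F_2$. In this section, spans and tensor products are over $\mathbb F_2$.

**Lemma 4.1.** *Let $0<\eta<1/2$ and $q\ge(d/\eta)^C$. There are a number $m_0=q^{O(\log\log d)}$, a multiset $\mathcal U\subseteq Y$ of size at most $m_0$, and a distribution $\pi_0$ on $Y$, with the following properties.*

1. *For uniform $u\in\mathcal U$, the value $u(1)$ is uniform in $F$.*
2. *Let $\Gamma\subseteq\mathcal U$ have density at least $\eta$, and let $H=\mathrm{span}\,\Gamma$. Then $|H|\ge|Y|/m_0$. Moreover, there is an even $R\le m_0$ such that each $v\in H$ has a path*
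$$0=b_0(v),\ b_1(v),\ \dots,\ b_R(v)=v$$
*with steps in $\Gamma\cup\{0\}$. For uniform $v\in H$, the law of each $b_j(v)$ is at most $m_0\pi_0$.*

*The distribution $\pi_0$ is uniform on a multiset of size at most $m_0|Y|$. Both multisets can be constructed in time polynomial in $m_0|Y|$.*

The proof is in Appendix B. We may assume $m_0\ge q^{10}$.

Let $\mathrm{sel}(v)\in\mathbb F_2^2$ consist of two fixed binary coordinates of $v(1)$. Put $Y_0=\ker\mathrm{sel}$, and fix a linear projection of $Y$ onto $Y_0$. Identify $Y_0$ with a space of polynomials of degree less than $d$ by any linear injection.

### 4.2 The reduction

Given $t$, take $\eta,T_0,\gamma$ from Theorem 3.1. Put
$$T=2T_0+t,\qquad J=CT,\qquad d=20TJ,\qquad L=5TJ.$$
Choose $q=t^{O(1)}$ large enough for Theorem 3.1, and for Lemma 4.1 with density $\eta/50$. Let $m$ be $L$ times $\lceil m_0/\epsilon_0\rceil^C$.

Take the system from Lemma 2.4. Order the variables of each equation cyclically, and let $p^+$ denote the variable after $p$.

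**Words.** A *state* is a tuple $(e,p,\mathrm{flag},a,b)$, drawn as follows.

- The incidence $(e,p)$ is uniform, and $a\in Y$ is uniform.
- The flag is *full* or *light*, with equal probability.
- The vector $b$ is uniform in $Y$ if the flag is full, and is drawn from $\pi_0$ if it is light.

A *word* $M$ consists of $m$ independent states and a uniform $y\in Y$. We write $\mu$ for this distribution, and regard $M$ as the expression
$$M=y+\sum_{i=1}^m\big(a_ix_{p_i}+b_ix_{p_i^+}\big).$$
The $i$th summand is a function on the four solutions of $e_i$. For $c\in Y$, the word $M+c$ has $y+c$ in place of $y$.

**Congruence.** Two such functions, possibly with constants added, are *equal* in either of two cases: they belong to the same equation and coincide, or both are the same expression $vx_p+c$, where $v=0$ is allowed.

Let $U$ be a subspace of $Y$. Words $M,M'$ are *congruent modulo $U$* if, after reduction modulo $U$, there are constants $c_i$ with $\sum_ic_i=y+y'$ such that the $i$th summand of $M$ plus $c_i$ equals the $i$th summand of $M'$, for every $i$.

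**The weighted graph.** Its vertices are pairs $(M,\alpha)$ with $\alpha\in\mathcal G$, taken modulo simultaneous translation by $Y_0$. A random edge is drawn as follows.

1. Choose $u^*\in Y$ and $u\in\mathcal U$ uniformly, conditioned on $\mathrm{sel}(u^*),\mathrm{sel}(u)$ being linearly independent. This event has probability $3/8$. Put $U=\mathrm{span}(u^*,u)$.
2. Choose a word $M$, and resample $M'$ from its congruence class modulo $U$.
3. Choose a uniform edge $(\alpha,\alpha')$ of $\mathcal G$, and join $(M,\alpha)$ to $(M',\alpha')$.

### 4.3 Completeness of the reduction

**Lemma 4.2.** *In the satisfiable case, the weighted graph has a 12-coloring whose monochromatic part has norm at most $2\sqrt{m\beta}$.*

*Proof.* Take the labeling $\sigma$ from Lemma 2.4. Let $M(\sigma)\in Y$ be the value of $M$ when each summand is evaluated at the label of its equation. Color $(M,\alpha)$ by two pieces of data: $\mathrm{sel}(M(\sigma))$, and the color of $\alpha$ given by the projection of $M(\sigma)$ to $Y_0$. This respects translations and uses 12 colors.

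Fix $U$. Call $M$ *bad* if, for some $i$, the $i$th summand modulo $U$ has the form $vx_p+c$ with $v\ne0$ and $(e_i,p)$ broken. On words that are not bad, $M(\sigma)$ modulo $U$ depends only on the congruence class.

So suppose $M,M'$ are congruent and neither is bad. Then $M(\sigma)-M'(\sigma)\in U$. Since $\mathrm{sel}$ is injective on $U$, either the values of $\mathrm{sel}$ differ or $M(\sigma)=M'(\sigma)$. In both cases the edge is properly colored.

Now condition on a class whose $i$th summand has linear part $vx_p$ with $v\neq0$. By cyclic symmetry, $e_i$ is uniform among the equations containing $p$. Hence bad words have conditional probability at most $m\beta$ in every class.

Let $\mathbf E_U$ be conditional expectation onto the classes, and let $D_U$ be multiplication by the indicator of bad words. Then $\|D_U\mathbf E_U\|\le\sqrt{m\beta}$. The monochromatic part is bounded entrywise by the average over $U$ of $D_U\mathbf E_U+\mathbf E_UD_U$, tensored with the walk on $\mathcal G$. ∎

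### 4.4 Soundness of the reduction

**Lemma 4.3.** *In the unsatisfiable case, every vertex set $I$ of measure at least $2^{-t}$ spans edge weight at least $\gamma$.*

Suppose that some $I$ does not. We derive a strategy for a repeated two-prover game that is too good.

**Step 1: From vertices to words.** Apply Theorem 3.1 with $I_M=\{\alpha:(M,\alpha)\in I\}$. The variable $K$ consists of $U$ and the class of $M$ modulo $U$. Let
$$S_{u^*,u}=\{M:0\in\mathcal L(K)\}.$$
By equivariance, this set has at most $4\cdot2^{T_0}$ points in each coset $M+Y$.

Let $B_0$ be the set of words that lie in $S_{u^*,u}$ for at least an $\eta$ fraction of the allowed pairs. Equivariance also gives $\mu(B_0)\ge2^{-T-\ell}$.

Let $S_u$ be the set of words that lie in $S_{u^*,u}$ for at least an $\eta/6$ fraction of all $u^*$. Define $S^*_{u^*}$ symmetrically. Then:

- $S_u$ is a union of classes modulo $u$, and $S^*_{u^*}$ is a union of classes modulo $u^*$;
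- each word of $B_0$ lies in at least an $\eta/6$ fraction of the sets of either family;
- each of $S_u$, $S^*_{u^*}$ and $B_0$ has at most $2^T$ points in each coset $M+Y$, and hence has measure at most $2^{T-\ell}$.

Divide the $m$ coordinates into $L$ equal groups. A *$(u,k)$-class* is specified by a congruence class modulo $u$ together with all states outside group $k$. Call it *thin* if the current set has conditional measure less than $2^{-4T}$ in it.

Starting from $B_0$, repeatedly delete a word $M$ if, for at least an $\eta/12$ fraction of $u\in\mathcal U$, it lies in $S_u$ and in a thin $(u,k)$-class for some $k$. Charge each deletion to these classes. The total measure deleted is at most
$$(12L/\eta)\,2^{-4T}\,2^{T-\ell}\le\mu(B_0)/2.$$

Let $B$ be the set that remains, and let $f=1_B$. For each $k$, every $M\in B$ satisfies
$$\mathbf E[f\mid(u,k)\text{-class of }M]\ge2^{-4T}\quad\text{for at least an }\eta/12\text{ fraction of }u.\tag{4}$$

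**Step 2: Choosing a group.** Call all vectors $a_i$ *free*, as well as the $b_i$ of full coordinates. The *view* of a word is all its data other than $y$ and the free vectors.

Let $X_k$ be the $\mathbb F_2$-space with the following formal basis: the constant $1$, and the variables that multiply free vectors in the first $k$ groups. This space depends only on the view. The group $Y\otimes X_k$ acts on words by addition and preserves $\mu$. For a subspace $U\le Y$, let $\mathbf A^k_U$ denote averaging over $U\otimes X_k$.

Translations by $u^*\otimes X_L$ preserve $S^*_{u^*}$. So Cauchy–Schwarz gives
$$\mathbf E_{u^*}\|\mathbf A^L_{u^*}f\|_2^2\ge(\eta\mu(B)/6)^2\,2^{\ell-T}\ge2^{-3T}\mu(B).$$
On each view, these operators are projections that are diagonal in the Fourier basis. By Jensen's inequality, averaging over $J$ independent directions therefore leaves expected squared norm at least $2^{-3TJ}\mu(B)$. The directions are linearly dependent with probability at most $2^{J-\ell}$.

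From now on, $U$ is a uniform $J$-dimensional subspace of $Y$. Put $\Psi_k=\mathbf E_U\|\mathbf A_U^kf\|_2^2$. We have shown that
$$\mu(B)\ge\Psi_0\ge\Psi_1\ge\dots\ge\Psi_L\ge2^{-4TJ}\mu(B).$$
Fix $k\geq 1$ with $\Psi_{k-1}\le2\Psi_k$. Write $X=X_k$ and $\mathbf A_U=\mathbf A_U^k$. Let $g_u$ be the conditional expectation of $f$ onto $(u,k)$-classes.

Translations by $U\otimes X_{k-1}$ permute the $(u,k)$-classes. So $\mathbf A_U^{k-1}$ commutes with this conditional expectation, and
$$\mathbf E_U\|\mathbf A_Ug_u\|_2^2\le\mathbf E_U\|\mathbf A_U^{k-1}g_u\|_2^2\le\Psi_{k-1}\le2\Psi_k.\tag{5}$$

Draw $(M,U)$ with density $f(M)\,\mathbf A_Uf(M)/\Psi_k$. Call this the *tilted* law. Its density is at most $2^{4TJ}$ relative to choosing $M\sim\mu|_B$ and $U$ independently.

Call $M+U\otimes X$ the *cell* of $M$. Given $U$ and the cell, $M$ is uniform on the points of $B$ in the cell. Their density is $\rho=\mathbf A_Uf(M)$, and
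$$\Pr[\rho<\theta]\le2^{4TJ}\theta.\tag{6}$$

**Step 3: A linear functional.** Fix an origin in each cell, and write $M$ as the origin plus $\xi\in U\otimes X$. For $w\in U^*$, let $\xi_w\in X$ be the contraction of $\xi$ with $w$.

Choose a uniform basis $w_1,\dots,w_J$ of $U^*$. Let $\delta_j$ be the expected value of $\log|X|$ minus the entropy of $\xi_{w_j}$, conditioned on $U$, the basis, the cell, and $\xi_{w_1},\dots,\xi_{w_{j-1}}$.

By symmetry, the $\delta_j$ are nondecreasing. By (6), their sum is $\mathbf E\log(1/\rho)\le5TJ$. So some $j<J/2$ has $\delta_{j+2}-\delta_{j+1}\le30T/J$, which is an arbitrarily small constant.

Let $U'$ be the common kernel of $w_1,\dots,w_j$. Condition on the *small cell* $M+U'\otimes X$, and put $w=w_{j+1}$ and $w'=w_{j+2}$. Let $\mu_1,\mu_2,\mu_3$ be the conditional laws of $\xi_w$, $\xi_{w'}$ and $\xi_w+\xi_{w'}$.

Each pair of these three variables has expected mutual information $\delta_{j+2}-\delta_{j+1}$. Call $w'$ *good* if all three pairs are within $10^{-4}$ of independent in total variation. By Pinsker's inequality, with probability $0.99$ at least 99% of the choices of $w'$ are good.

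Suppose $w'$ is good. Write $\|\cdot\|$ for total variation distance, and $\mu_1+h$ for a translate of $\mu_1$. Comparing the pairs $(\xi_w,\xi_{w'})$ and $(\xi_w+\xi_{w'},\xi_{w'})$ gives
$$\mathbf E_{h\sim\mu_2}\|(\mu_1+h)-\mu_3\|\le2\cdot10^{-4}.$$
So the set $G_2=\{h:\|(\mu_1+h)-\mu_3\|\le0.02\}$ has $\mu_2$-measure at least $0.99$.

If $\|(\mu_2+h)-\mu_2\|\le1/2$, then $G_2$ meets $G_2+h$, and so $\|(\mu_1+h)-\mu_1\|\le0.04$. The same implication holds with $\mu_1$ and $\mu_2$ exchanged. Consequently every element of
$$X^0=\{h:\|(\mu_1+h)-\mu_1\|\le1/2\}$$
moves $\mu_1$ by at most $0.04$. Thus $X^0$ is a subspace, and $G_2$ lies in one of its cosets. Note that $X^0$ does not depend on $w'$.

We claim that $1\notin X^0$ with probability $1-o(1)$. Let $U''=U'\cap\ker w$, and let $v$ be uniform in $U'\setminus U''$. Then
$$\frac{\mu_1(\xi_w+1)}{\mu_1(\xi_w)}=\frac{\mathbf A_{U''}f(M+v)}{\mathbf A_{U''}f(M)}.$$
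By (6) and Fact 2.1, the denominator on the right is at least $2^{-5TJ}$, except with probability $2^{1-T}$.

Before tilting, $v$ is uniform in $Y\setminus U''$ given $(M,U'')$. Since $B$ has at most $2^T$ points in each coset of $Y$, the numerator then has mean at most $2^{T+1-\ell}$. After tilting, its mean is at most $2^{4TJ+T+1-\ell}\le2^{-10TJ}$. So the ratio is $o(1)$ with probability $1-o(1)$, which proves the claim.

When these events hold, choose a linear functional $Z$ on $X$ that vanishes on $X^0$ and has $Z(1)=1$. Otherwise, choose any $Z$ with $Z(1)=1$. The functional $Z$ assigns a bit to each $x_{p_i}$ in group $k$, and a solution to the equation of each full coordinate there.

For good $w'$, the bit $Z(\xi_{w'})$ takes one value with probability at least $0.99$. Let $\xi,\xi'$ be independent samples from the same small cell. Then $Z(\xi-\xi')$ is a vector of $U'$. If it is nonzero, $w'$ detects it with probability at least $1/3$. So it is nonzero with probability at most $3(0.02+0.01)$.

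Let $G$ be the set of points of $B$ at which $Z\xi$ takes its most likely value in their small cell. We have proved that $\Pr[M\in G]\ge1/2$.

**Step 4: Short lists containing $Z$.** Give each coordinate of group $k$ an independent uniform bit. Call a coordinate *top* if it is full and its bit is 1. Obtain $\Theta\le X$ by dropping the basis vector $x_{p_i^+}$ for each full coordinate $i$ of group $k$ that is not top.

Let $\mathcal L_u$ be the set of functionals $Z'$ on $\Theta$ with $Z'(1)=1$ such that, for some $c\in Y$ and some nonzero $w\in(U')^*$,
$$\Big|\mathop{\mathbf E}_{\xi\in U'\otimes\Theta}g_u(M+c+\xi)\,(-1)^{w(Z'\xi)}\Big|\ge2^{-6TJ}.$$
By Parseval's identity, $|\mathcal L_u|\le2^{\ell+12TJ}$.

Given $U'$, this list depends only on the following data:

- the states outside group $k$;
- for each coordinate of group $k$, its summand modulo $u$ and modulo constants, and the affine functions that $\Theta$ allows there.

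In particular, the list does not depend on $p_i$ if $i$ is top. It does not depend on $e_i$ if $b_i=0$ and $i$ is not top.

We claim that $Z|_\Theta\in\mathcal L_u$ with probability at least $\eta/25$, when $u\in\mathcal U$ is uniform. Let $G_u=G\cap\{g_u\ge2^{-4T}\}$. By (4), $\Pr[M\in G_u]\ge\eta/24$. By (5), the tilted probability that $\mathbf A_Ug_u>2^T\rho$ is at most $2\cdot2^{-2T}$.

Apply Fact 2.1 within the cell, to its partition into cosets of $U'\otimes\Theta$. Let $\rho'$ be the density of $B$ in the coset of $M$. Outside an event of probability $O(2^{-T})$, the following hold whenever $M\in G_u$:

- $\rho'\ge2^{-5TJ}$;
- $g_u$ has mean at most $2^{2T}\rho'$ on the coset;
- $G_u$ has density at least $2^{-T}\rho'$ in the coset.

On this coset, $G_u$ lies in one level set of $\xi\mapsto Z\xi$. The indicator of that level set is a signed average of the characters $(-1)^{w(Z\xi)}$, of which there are at least $2^{J/2}$. So $g_u$ has a coefficient, at some $w\ne0$, of modulus at least
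$$\big(2^{-5T}-2^{2T-J/2}\big)\rho'\ge2^{-6TJ}.$$
This proves the claim.

Hence, with probability at least $\eta/50$, the set $\Gamma=\{u:Z|_\Theta\in\mathcal L_u\}$ has density at least $\eta/50$. There are only $2^{O(m_0)}$ possibilities for $\Gamma$, $U$ and the basis. Condition on the most likely one in which $\Gamma$ has this density.

We obtain a law $\nu$ on words and bits whose density, with respect to the original product law, is $2^{O(m_0)}$. Under $\nu$, the functional $Z$ is determined by $M$, and $Z|_\Theta\in\mathcal L_u$ for every $u\in\Gamma$.

**Step 5: A repeated game.** Take $H$, $R$ and the paths for $\Gamma$ from Lemma 4.1. Fix a basis of $H$ contained in $\Gamma$.

Draw an *active* coordinate as follows. Choose an incidence $(e,p)$, vectors $a,v\in H$, and a *position* $r\in\{0,\dots,R+1\}$, all uniformly.

- If $r<R$, the state is light, $b=b_r(v)$, and the bit is uniform.
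- If $r=R$, the state is full, $b=v$, and the bit is 0.
- If $r=R+1$, the state is full, $b=v$, and the bit is 1.

By Lemma 4.1, this law is at most $4m_0^2$ times the original law of a state and its bit. So we may generate each coordinate of group $k$ by making it active with probability $1/(4m_0^2)$, and otherwise drawing it from a residual law.

Extend $\nu$ to these hidden choices by using their conditional law given the word and the bits. This keeps the density bound. Let $W_0$ consist of the set of active coordinates, together with the states and bits of all other coordinates.

Consider the following game, in which the verifier draws $(e,p,v,r)$ uniformly.

- The first prover receives $(e,p,v,\lfloor r/2\rfloor)$ and answers with a bit.
- The second prover receives only $p$ if $r=0$, and only $e$ if $r=R+1$. Otherwise it receives $(e,p,v,\lceil r/2\rceil)$. It answers with a solution of $e$ if $r=R+1$, and with a bit otherwise.

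The provers win if they give $x_p$ the same value. This is a projection game. If they win at every position for some $(e,p,v)$, then the second prover's answers to $e$ and to $p$ agree. So the value is at most $1-\epsilon_0/(R+2)$.

The active coordinates are independent copies of this game, and $Z$ supplies answers that win all of them. Fix either prover. Let $W$ consist of $W_0$ and this prover's questions, and let $A$ be its answers as supplied by $Z$. Consider the following pieces of information.

1. For each $u\in\Gamma$: the positions of the coordinates whose question specifies a path step in direction $u$. Zero steps are assigned to one fixed element of $\Gamma$.
2. For each basis vector $u$ of $H$: its coefficient in the vector $a$ of every active coordinate. Where the question is just $e$, we take instead its coefficient in the whole summand modulo constants.
3. For the first prover only: the positions of the coordinates whose question specifies $\{R,R+1\}$.

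Under the product law, these $O(m_0)$ pieces are independent given $W$.

If a piece of type 1 or 2 is withheld, the rest still determines $\mathcal L_u$ for the corresponding $u$, by the description in Step 4. If the piece of type 3 is withheld, the rest determines $M$ up to $y$, and hence determines $Z$ up to $2^\ell$ possibilities. Lemma 2.2 therefore gives $H(A|W)=O(m_0^2)$ under $\nu$.

Let each prover sample its answers from the conditional law of $A$ given $W$ under $\nu$. By Jensen's inequality, both recover their answers with $\nu$-probability $2^{-O(m_0^2)}$. By the density bound, they also win with probability $2^{-O(m_0^2)}$ under the product law.

Under that law, $W_0$ is shared randomness, and the number of copies is binomial with mean $m/(4Lm_0^2)$. Parallel repetition bounds the winning probability by
$$2^{-\Omega(\epsilon_0^2m/(Lm_0^4))}.$$
This contradicts the choice of $m$, and Lemma 4.3 is proved. ∎

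### 4.5 Proof of Theorem 1.1

We have $m_0=t^{O(\log\log t)}$. Take
$$t=\big\lfloor(\log N)^{c'/\log\log\log N}\big\rfloor,$$
with $c'>0$ so small that $m_0\le(\log N)^{c_1/2}$. Then $m=\mathrm{polylog}\,N$. The weighted graph can be constructed in time $2^{\mathrm{polylog}N}$, and $\log n_0=\mathrm{polylog}\,N$.

Apply Lemma 2.5 with $\delta=2^{-t}$. Since $\log|\mathcal G|\le m_0$, we have $\Delta=2^{O(m_0)}$. It follows that $2\sqrt{m\beta}\le1/(2\Delta)$ for large $N$.

By Lemma 4.2, the output is 24-colorable in the satisfiable case. By Lemma 4.3, it otherwise has no independent set of relative size $2^{1-t}$. Finally, $\log N\le\log n\le\mathrm{polylog}\,N$, so $2^{t-1}\ge Q$ for a suitable $c>0$. ∎

## References

- [ALMSS98] S. Arora, C. Lund, R. Motwani, M. Sudan, M. Szegedy. Proof verification and the hardness of approximation problems. J. ACM, 1998.
- [BBKO21] L. Barto, J. Bulín, A. Krokhin, J. Opršal. Algebraic approach to promise constraint satisfaction. J. ACM, 2021.
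- [BGH+15] B. Barak, P. Gopalan, J. Håstad, R. Meka, P. Raghavendra, D. Steurer. Making the long code shorter. SIAM J. Comput., 2015.
- [BK22] A. Bhangale, S. Khot. UG-hardness to NP-hardness by losing half. Theory of Computing, 2022.
- [BKS19] B. Barak, P. Kothari, D. Steurer. Small-set expansion in shortcode graph and the 2-to-2 conjecture. ITCS 2019.
- [DFKRS11] I. Dinur, E. Fischer, G. Kindler, R. Raz, S. Safra. PCP characterizations of NP: toward a polynomially-small error-probability. Comput. Complexity, 2011.
- [DHSV15] I. Dinur, P. Harsha, S. Srinivasan, G. Varma. Derandomized graph product results using the low degree long code. STACS 2015.
- [DKKMS18] I. Dinur, S. Khot, G. Kindler, D. Minzer, M. Safra. Towards a proof of the 2-to-1 games conjecture? STOC 2018.
- [DKYY26] K. Deguchi, K. Kawarabayashi, H. Yoneda, M. Yoneda. An $O(n^{0.1537})$-coloring algorithm for 3-colorable graphs. arXiv:2610.35859.
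- [DMR09] I. Dinur, E. Mossel, O. Regev. Conditional hardness for approximate coloring. SIAM J. Comput., 2009.
- [DS10] I. Dinur, I. Shinkar. On the conditional hardness of coloring a 4-colorable graph with super-constant number of colors. APPROX 2010.
- [FMW26] Y. Fei, D. Minzer, S. Wang. On the hardness of 4-to-1 games with perfect completeness. arXiv:2610.12378.
- [HMS23] Y. Hecht, D. Minzer, M. Safra. NP-hardness of almost coloring almost 3-colorable graphs. APPROX/RANDOM 2023.
- [HS26] I. Hair, A. Sahai. Polynomial-factor deterministic NP-hardness for SVP in every $\ell_p$ norm with $p>2$. arXiv:2608.14529.
- [KMS98] D. Karger, R. Motwani, M. Sudan. Approximate graph coloring by semidefinite programming. J. ACM, 1998.
- [KMS23] S. Khot, D. Minzer, M. Safra. Pseudorandom sets in Grassmann graph have near-perfect expansion. Ann. of Math., 2023.
- [KP06] S. Khot, A. Ponnuswami. Better inapproximability results for MaxClique, chromatic number and Min-3Lin-Deletion. ICALP 2006.
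- [KS14] S. Khot, R. Saket. Hardness of coloring 2-colorable 12-uniform hypergraphs with $2^{(\log n)^{\Omega(1)}}$ colors. FOCS 2014.
- [OAI26] OpenAI. Hardness of finding large independent sets in three-colorable graphs. Preprint, github.com/openai/math, 2026.
- [Rao11] A. Rao. Parallel repetition in projection games and a concentration bound. SIAM J. Comput., 2011.
- [STV01] M. Sudan, L. Trevisan, S. Vadhan. Pseudorandom generators without the XOR lemma. JCSS, 2001.
- [Tao10] T. Tao. Sumset and inverse sumset theory for Shannon entropy. Combin. Probab. Comput., 2010.
- [Wei80] F. Weissler. Logarithmic Sobolev inequalities and hypercontractive estimates on the circle. J. Funct. Anal., 1980.
- [WZ20] M. Wrochna, S. Živný. Improved hardness for $H$-colourings of $G$-colourable graphs. SODA 2020.

## A Spreading the Errors

We prove Lemma 2.4. Index the variables by points of $\{0,1\}^r$, where $r=\lceil\log N\rceil$. Let $F'$ be a field of characteristic 2 with $r+2\le|F'|\le2(r+2)$. Encode an assignment by the bits $\mathrm{Tr}(\theta P(z))$, for $(z,\theta)\in(F')^r\times F'$, where $P$ is its multilinear extension.

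Each variable is a sum of $2(r+1)$ of these bits, each at a uniformly distributed location. Indeed, interpolation on a line with a uniform direction writes the variable as $\sum_{i=1}^{r+1}\mathrm{Tr}(c_iP(z_i))$, with each $z_i$ uniform. Split each $c_i$ as $\theta_i+(\theta_i+c_i)$, with $\theta_i$ uniform.

Introduce $2(r+1)$ tables of new variables, one for each of these queries. A *check* consists of an original equation and independent decoding randomness for three variables. It asserts that a sum $v_1+\dots+v_j$ of at most $6(r+1)$ table entries has a given value. Replace it, using private variables $s_i$, by
$$s_2=v_1+v_2,\qquad s_i=s_{i-1}+v_i\quad(2<i\le j-2),\qquad s_{j-2}+v_{j-1}+v_j=\text{the given value}.$$
Each of these equations has three distinct variables.

In the satisfiable case, fill the tables with the encoding of the good assignment, and give the $s_i$ their correct values. For a violated check, label the last equation with $v_j$ flipped. Broken incidences then occur only at table entries. Every occurrence of a variable in an original equation queries a given entry equally often. So at most a $\beta$ fraction of the incidences at each entry are broken.

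In the other case, fix any labeling, and decode each original variable independently from the tables. The expected fraction of violated original equations equals the fraction of violated checks. So at least a $(\log N)^{-c_2}$ fraction of the checks are violated. Each violated check contains a broken incidence among its $O(r)$ incidences. ∎

## B Paths in Few Directions

We prove Lemma 4.1. Let $Y_d$ be the dual of the polynomials of degree less than $d$, and let $\varepsilon_\tau\in Y_d$ be evaluation at $\tau\in F$. Let $r=O(\log\log d)$ be the number of iterations of $d\mapsto2\lceil\sqrt d\rceil-1$ needed to reach a value at most 5. A *$\Gamma$-path* is a path whose steps lie in $\Gamma$.

**Claim B.1.** *There are a multiset $\mathcal U\subseteq Y_d$ and a set $\mathcal S\subseteq Y_d$ containing $0$, both of size $q^{O(r+1)}$, and a set $\mathcal P$ of at most $q^3$ linear maps containing the identity, with the following properties. For uniform $u\in\mathcal U$, the value $u(1)$ is uniform. Suppose $q\ge100\cdot4^rd/\eta^2$ and $\Gamma\subseteq\mathcal U$ has density at least $\eta$. Then there is an $\mathbb F_2$-subspace $H_0$ of codimension at most $\rho=\log(1/\eta)+r$ such that each $v\in H_0$ is joined to $0$ by a $\Gamma$-path inside $\{Pv+s:P\in\mathcal P,\ s\in\mathcal S\}$.*

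*Proof.* For $d\le5$, take $\mathcal U=\mathcal S=Y_d$, $\mathcal P=\{\mathrm{id}\}$ and $H_0=\mathrm{span}\,\Gamma$.

Otherwise, put $a=\lceil\sqrt d\rceil$ and $d'=2a-1$. Regard a polynomial of degree less than $d$ as bivariate, by replacing $X^{i+aj}$ with $X_1^iX_2^j$ for $i,j<a$. Each point $z\in F^2$ gives an evaluation functional $e_z\in Y_d$. The points of any $a\times a$ grid span $Y_d$ over $F$.

A parametrized line $\Lambda(\tau)=z+\tau h$, with $z,h\in F^2$, gives an $F$-linear map $\iota_\Lambda:Y_{d'}\to Y_d$ that sends $\varepsilon_\tau$ to $e_{\Lambda(\tau)}$. This map preserves the value at the constant polynomial. Let $\mathcal U$ be the union, over all $q^4$ lines, of the images of the multiset for $d'$.

Call a line *dense* if the preimage of $\Gamma$ has density at least $\eta/2$. At least an $\eta/2$ fraction of the lines are dense. By induction, each dense line has a subspace $H_\Lambda\le Y_{d'}$ of codimension at most $\rho$.

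Call a vector *basic* if it is the image of some $\lambda\varepsilon_\tau+\lambda'\varepsilon_{\tau'}\in H_\Lambda$. Each basic vector is joined to $0$ by a $\Gamma$-path. All these paths lie in a set $\mathcal S_0$ that does not depend on $\Gamma$, and that is at most $q^{O(1)}$ times as large as the set $\mathcal S$ for $d'$.

Call a parameter $\tau'$ of a dense line *free* if $H_\Lambda+F\varepsilon_{\tau'}=Y_{d'}$. Through the trace, the annihilator of $H_\Lambda$ consists of at most $2^\rho$ polynomials of degree less than $d'$. A parameter is free unless it is a root of a nonzero one. So fewer than $\eta q/8$ parameters are not free.

Write $z\to z'$ if some dense line passes through $z$, and passes through $z'$ at a free parameter. In that case there is an $\mathbb F_2$-linear map $\lambda\mapsto\lambda'$ such that $\lambda e_z+\lambda'e_{z'}$ is basic.

The points of a random line are pairwise independent and uniform. So the relation $\to$ has density at least $\eta/4$. Fix $z_0$ such that $\mathcal N=\{z:z\to z_0\}$ has density at least $\eta/4$.

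By Chebyshev's inequality, all but a $16/(\eta q)\le\eta/4$ fraction of the lines have at least $\eta q/8$ parameters in $\mathcal N$. So at least an $\eta/4$ fraction of the lines are dense and have a free parameter in $\mathcal N$. Every point $z$ of such a line satisfies $z\to z'\to z_0$ for some $z'$.

By Chebyshev's inequality again, the points on none of these lines have density at most $4/(\eta q)<1/a^2$. Hence some translate of a fixed $a\times a$ grid avoids them. In each translate, fix beforehand points $z_1,\dots,z_d$ whose functionals form an $F$-basis. Let $\mathcal P$ consist of the projections onto the initial segments of these bases.

For the good translate, there are $\mathbb F_2$-linear maps $\gamma_i$ such that each $\lambda e_{z_i}+\gamma_i(\lambda)e_{z_0}$ is a sum of two basic vectors. For $v=\sum_i\lambda_ie_{z_i}$, put $\gamma(v)=\sum_i\gamma_i(\lambda_i)$. A dense line through $z_0$ gives a subspace $F_0\le F$ of codimension at most $\rho$ such that every vector in $F_0e_{z_0}$ is basic. Set $H_0=\gamma^{-1}(F_0)$.

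To reach $v\in H_0$, add the two basic vectors for each $i=1,\dots,d$ in turn, and then add $\gamma(v)e_{z_0}$. Every vertex on the way is the sum of some $Pv$, an $F$-combination of three points of the plane, and an element of $\mathcal S_0$. Let $\mathcal S$ consist of all sums of the last two kinds of terms. It has size at most $q^9|\mathcal S_0|$. ∎

To finish, let $\pi_0$ be the law of $Pv+s$, where $P\in\mathcal P$, $s\in\mathcal S$ and $v\in Y$ are uniform.

We have $H_0\le H=\mathrm{span}\,\Gamma$, so at most $\rho$ elements of $\Gamma$ form a basis of $H$ modulo $H_0$. To reach $v\in H$, follow a path without repeated vertices to its component $v_0\in H_0$, and then add the required elements of this basis. Pad all paths with zero steps to a common even length, which is at most $|\mathcal P||\mathcal S|+\rho+1$.

Let $v\in H$ be uniform. For fixed $P$ and $s$, the law of $Pv_0+s$ is at most $2^\rho|\mathcal P||\mathcal S|\pi_0$. Each of the final partial sums has law at most $2^\rho$ times the uniform law on $Y$, and the uniform law is at most $|\mathcal P||\mathcal S|\pi_0$. Summing over these possibilities bounds the law of each $b_j(v)$ by $q^{O(\log\log d)}\pi_0$. ∎
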